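# Connected sums of three-manifolds as Lagrangian submanifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $T^3\#T^3$ has no Lagrangian embedding in $\mathbb C^3$. More generally, let $L$ be a connected sum of two or more closed oriented 3-manifolds, each with $b_1\ge2$ and nonzero Alexander polynomial. Then $L$ is never a displaceable Lagrangian in a closed symplectic 6-manifold. We assume neither monotonicity nor unobstructedness. The proof solves the Maurer–Cartan equation of $L$ over a noncommutative ring, using a new embedding theorem for quotients of free products.

## 1. Introduction

Which closed manifolds are Lagrangian submanifolds of $\mathbb C^n$? For monotone embeddings, Floer homology gives strong restrictions, such as those of Oganesyan and Sun [OS] on Maslov numbers of products and connected sums. Without monotonicity the question is open even for orientable $L\subset\mathbb C^3$. The following is known.

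* $b_1(L)>0$ (Gromov [Gr]).
* A prime $L$ embeds if and only if $L\cong S^1\times\Sigma_g$ (Fukaya [Fu1], Irie [Ir]).
* Every $Y\#(S^1\times S^2)$ embeds (Ekholm–Eliashberg–Murphy–Smith [EEMS]).
* A monotone $L$ is a product $S^1\times\Sigma_g$ (Damian [Da], Evans–Kędra [EK]).

This leaves connected sums with no $S^1\times S^2$ summand, in particular sums of aspherical manifolds. That question is raised in [Fu1, Problem 11.1], [EK, Question 5] and [Sm, Question 2.1]. Smith writes that "essentially nothing is known" about sums of hyperbolic 3-manifolds. Li [Li] recently excluded sums of spin aspherical manifolds in even dimensions and records the three-dimensional question as open. To my knowledge, even $T^3\#T^3$ had not been excluded.

Call a closed connected oriented 3-manifold $M$ *rationally fibred* if some epimorphism $\pi_1M\to\mathbb Z$ has kernel $K$ with $\dim H_1(K;\mathbb Q)<\infty$. Surface bundles over the circle are examples. So is any $M$ with $b_1>0$ and nonzero Alexander polynomial, by taking a generic epimorphism.

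**Theorem A.** *Let $k\ge2$, and let $L$ be a closed oriented 3-manifold satisfying one of the following.*

1. *$L=M_1\#\cdots\#M_k\#Q$, where each $M_i$ is rationally fibred with $b_1(M_i)\ge2$, and $b_1(Q)=0$.*
2. *$L$ has the complex cohomology ring of $\#_{i=1}^k(S^1\times\Sigma_{g_i})$, with all $g_i\geq1$.*

*Then no Lagrangian embedding of $L$ in a closed symplectic 6-manifold is Hamiltonian displaceable. In particular, $L$ has no Lagrangian embedding in $\mathbb C^3$.*

The last assertion follows by placing a large ball inside a flat torus. The theorem covers, for example, all nontrivial sums of hyperbolic mapping tori whose monodromies fix a nonzero class in $H_1$ of the fibre. With [Fu1, Ir, EEMS] it gives a classification.

**Corollary B.** *Suppose each prime summand of a closed oriented 3-manifold $L$ either is $S^1\times S^2$, or has $b_1\ge2$ and nonzero Alexander polynomial. Then $L$ has a Lagrangian embedding in $\mathbb C^3$ if and only if $L\cong S^1\times\Sigma_g$ or $L$ has an $S^1\times S^2$ summand.*

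In particular, a nontrivial connected sum of prime orientable Lagrangians of $\mathbb C^3$ is again Lagrangian exactly when one of them is $S^1\times S^2$. We do not settle the remaining cases, such as aspherical summands with $b_1=1$ or zero Alexander polynomial.

**Method.** Discs of Maslov index zero may obstruct every ordinary bounding cochain. As in Cho–Hong–Lau [CHL], we use the universal noncommutative one. Its coefficients lie in the Jacobi algebra $J$ of a potential $W$, and the difficulty is to show that $J\ne0$.

Each separating sphere gives an identity among the classical relations. Discs whose boundaries cross the sphere turn this identity into a new relation, and these relations might generate the unit ideal. However, they say that a certain graph Laplacian has zero column sums. Section 2 shows that such relations cause no collapse. Section 3 deduces that $J$ is nonzero with trivial centre, whatever the discs are. Triviality of the centre then controls the discs of Maslov index two.

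The only analytic inputs are the results (F1) and (F2) of Fukaya and Fukaya–Oh–Ohta–Ono, stated in Section 4.

## 2. Laplacian relations in free products

Algebras are unital and over $\mathbb C$. An algebra is *embeddable* if it is a subalgebra of a skew field. It is *connected* if it is $\mathbb N$-graded, with finite-dimensional pieces and degree-zero part $\mathbb C$. We write $R^+$ for the positive part and $h_R(q)$ for the Hilbert series. A dg algebra is *acyclic* if its homology lies in degree zero.

We use these facts from Cohn [Co2, Chapters 4–5].

* A free product $F$ of skew fields and copies of $\mathbb C[u^{\pm1}]$ is a free ideal ring. Its universal localization at all full square matrices is a skew field $\mathcal U(F)\supset F$. In particular, free products of embeddable algebras are embeddable.
* A square matrix that becomes invertible over some skew field is full.
* (Cramer's rule.) A square matrix over a universal localization of a ring $F$ is stably associated to the image of a square matrix over $F$.

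Also, a derivation into a bimodule over a universal localization extends uniquely to that localization.

For connected $R_i$, the positive part of $R=R_1*\cdots*R_k$ is the direct sum of the spaces $R_{i_1}^+\otimes\cdots\otimes R_{i_m}^+$ with consecutive indices distinct. We call the indices *colours*, and we call products of homogeneous elements in these spaces *reduced words*.

**Theorem 2.1.** *Let $R_1,\dots,R_k$ be connected and embeddable, with $k\ge2$. For $i\neq j$, let $P_{ij}\in R$ be a linear combination of reduced words of degree $d$ that begin with colour $i$ and end with colour $j$. Suppose the directed graph with an edge $i\to j$ whenever $P_{ij}\ne0$ is strongly connected. Put*
$$\mu_i=\sum_{j\ne i}(P_{ij}-P_{ji}),\qquad I=(\mu_1,\dots,\mu_k),\qquad B=R/I .$$
*Then $B$ is embeddable. Moreover, the dg algebra $R*\mathbb C\langle s_1,\dots,s_{k-1}\rangle$, with $|s_i|=1$ and $ds_i=\mu_i$, is acyclic.*

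The second conclusion says that $\mu_1,\dots,\mu_{k-1}$ are inert in the sense of Anick [An]. The theorem is a linear relative of Adian's embedding theorem for semigroups [Ad]. Step 1 is inspired by Magnus's method for one-relator groups; compare [LL].

**Proof.** Let $\Delta$ be the $k\times k$ matrix with off-diagonal entries $P_{ij}$ and zero row sums. Its column sums are the $-\mu_j$, and $\sum\mu_j=0$. A prime on a $k\times k$ matrix denotes deletion of the last row and column.

*Step 1: a solution in a skew field.* Choose a skew field $D\supset R$. Take free invertible variables $u_i(n)$ for $i<k$, set $u_k(n)=1$, and put
$$F_{[a,b]}=D*\mathbb C\langle u_i(n)^{\pm1}:a\le n\le b\rangle .$$
Let $w=a_1\cdots a_m$ be a reduced word of degree $d$, with colours $i_r$ and partial degrees $n_r=\deg(a_1\cdots a_r)$. Define
$$\widehat w=\prod_{r=1}^m u_{i_r}(n_{r-1})\,a_r\,u_{i_r}(n_r)^{-1},$$
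and extend linearly. Then $\widehat P_{ij}=x_iQ_{ij}y_j$, where $x_i=u_i(0)$, $y_j=u_j(d)^{-1}$ and $Q_{ij}\in F_{[1,d-1]}$. Setting all $u$'s equal to $1$ shows that $Q_{ij}\ne0$ exactly when $P_{ij}\neq0$.

Let $A$ be obtained from $F_{[0,d]}/(\widehat\mu_i)$ by inverting $\widehat\Delta'$. Let $M$ have off-diagonal entries $x_iQ_{ij}$ and zero column sums. The relations say $My=0$, and they imply $\widehat\Delta=M\operatorname{diag}(y)$. Thus $A$ is obtained from $F_{[0,d-1]}$ by two universal localizations. First invert $M'$, and then invert the entries of the unique solution $y$ with $y_k=1$.

Both inversions are possible in $\mathcal U_0=\mathcal U(F_{[0,d-1]})$. To see this, fix a vertex $r$. By strong connectivity there is an injection $\ell:\{1,\dots,k\}\to\mathbb Z$ such that each $j\ne r$ receives an edge from a vertex of smaller $\ell$. Translate it so that $\ell(k)=0$. Let $\pi(j)$ be the in-neighbour of $j$ with least $\ell$. Specialize
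$$x_i\mapsto\epsilon^{\ell(i)}\in\mathcal U(F_{[1,d-1]})((\epsilon)).$$
After right multiplication by a nonzero element, column $j\ne r$ of $M$ is congruent to $e_{\pi(j)}-e_j$ modulo $\epsilon$. Deleting row and column $r$ therefore leaves a matrix that is triangular and invertible modulo $\epsilon$. So the corresponding submatrix of $M$ is full, hence invertible over $\mathcal U_0$. For $r=k$ this inverts $M'$. For $r<k$ it shows $y_r\ne0$.

We obtain a homomorphism $A\to\mathcal U_0$. Symmetrically, use the matrix with off-diagonal entries $Q_{ij}y_j$ and zero row sums. This shows that $A$ is an iterated universal localization of $F_{[1,d]}$ and maps to $\mathcal U_1=\mathcal U(F_{[1,d]})$.

Let $\Phi$ be a full matrix over $F_{[1,d]}$. By Cramer's rule it is stably associated over $A$ to a matrix over $F_{[0,d-1]}$. The latter is invertible over $\mathcal U_1$, hence full, hence invertible over $\mathcal U_0$. So $\Phi$ is invertible over $\mathcal U_0$. This gives a homomorphism $\mathcal U_1\to\mathcal U_0$ compatible with $A$. Its image is a skew field containing $F_{[0,d-1]}$, so it is an isomorphism.

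Composing with the shift $\mathcal U_0\to\mathcal U_1$ gives an automorphism $\sigma$ of $\mathcal U_0$. It fixes $D$ and sends $u_i(n)$ to $u_i(n+1)$ for $0\le n<d$. The skew Laurent ring $E=\mathcal U_0[z^{\pm1};\sigma]$ is an Ore domain, so it is embeddable. Define a graded homomorphism
$$\phi:R\to E,\qquad \phi(a)=u_i(0)\,a z^{\deg a}\,u_i(0)^{-1}\quad(a\in R_i\text{ homogeneous}).$$
In degree $d$ we have $\phi(w)=\widehat wz^d$. Hence $\phi(I)=0$ and $\phi(\Delta')$ is invertible. Also $\phi$ is injective on each $R_i$. Steps 2–4 show that $\ker\phi=I$.

*Step 2: differentiating a relation.* Let $\Xi=\bigoplus_{i<k}E\xi_iE$ be a free bimodule, and set $\xi_k=0$. Let $\delta:R\to\Xi$ be the derivation with $\delta a=[\xi_i,\phi(a)]$ for $a\in R_i$. Let $\mathsf H:\Xi\to\Xi$ be the bimodule map $\xi_i\mapsto\delta\mu_i$. We claim that
$$\phi(f)=0\ \Longrightarrow\ \delta f\in\operatorname{im}\mathsf H. \tag{1}$$

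Define a derivation $\partial:F_{[0,d]}\to\operatorname{coker}\mathsf H$ by $\partial D=0$ and $\partial u_i(n)=z^n\xi_iz^{-n}u_i(n)$. Then $\partial(\widehat w)z^d=\delta w$, so $\partial$ kills each $\widehat\mu_i$. It therefore induces compatible derivations of $A$ and $\mathcal U_0$. The identity $\partial(\sigma g)=z\,\partial(g)z^{-1}$ holds on $F_{[0,d-1]}$, hence on $\mathcal U_0$. So $\partial$ extends to $E$ with $\partial z=0$. Now $\partial\phi=\delta$ modulo $\operatorname{im}\mathsf H$, which proves (1).

*Step 3: removing denominators.* Put $B_1=\phi(R)$. The Leibniz rule gives
$$\delta\mu_i\equiv-\sum_{j<k}\xi_j\,\phi(\Delta_{ji})-\sum_{j<k}\phi(\Delta_{ij})\,\xi_j \pmod{\textstyle\sum_jB_1^+\xi_jB_1^+}.$$
So $\mathsf H$ acts on $((E/B_1)\otimes E)^{k-1}$. This action is injective: on the component of lowest degree in the left factor, it acts through the invertible matrix $-\phi(\Delta')$ on the right factor. Symmetrically, $\mathsf H$ is injective on $(E\otimes(E/B_1))^{k-1}$.

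Hence $\mathsf H\tau\in(B_1\otimes B_1)^{k-1}$ implies $\tau\in(B_1\otimes B_1)^{k-1}$. Writing $\tau=\sum\phi(p)\xi_i\phi(q)$, we get $\mathsf H\tau=\delta(\sum p\mu_iq)$. By (1), every $f\in\ker\phi$ can therefore be changed by an element of $I$ so that $\delta f=0$.

*Step 4: injectivity.* Suppose $f\in\ker\phi\setminus I$ is homogeneous of least degree. By Step 3 we may assume $\delta f=0$.

For $l\le k$, let $\delta_l:R\to R\otimes R$ be the derivation equal to $a\mapsto1\otimes a-a\otimes1$ on $R_l$ and zero on the other factors. Then $(\phi\otimes\phi)\delta_lf=0$ for $l<k$. The same holds for $l=k$, since $\sum_l\delta_lf=1\otimes f-f\otimes1$.

Let $f_l$ and $f^l$ be the parts of $f$ that begin and end with colour $l$, respectively. Then $\delta_lf$ equals $1\otimes f_l-f^l\otimes1$ plus terms in $R^+\otimes R^+$. Comparing bidegrees gives $\phi(f_l)=0$. By minimality of $\deg f$, the terms in $R^+\otimes R^+$ vanish in $B\otimes B$.

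Let $\rho_l:B\to R_l$ be the retraction killing the other colours. The map $p\otimes q\mapsto\rho_l(p)q$ kills $\delta_lf$, because $\delta_lf$ is a sum of terms $p\otimes aq-pa\otimes q$ with $a\in R_l$. Thus $f_l=\rho_l(f^l)$ in $B$. Since $\phi$ is injective on $R_l$, we get $f_l\in I$ for every $l$. Then $f=\sum f_l\in I$, a contradiction. So $B$ embeds in $E$.

*Step 5: acyclicity.* Since $R^+=\bigoplus_iR_i^+\otimes_{R_i}R$, there is an exact sequence
$$B^{k-1}\xrightarrow{\ \nu\ }\bigoplus_iR_i^+\otimes_{R_i}B\longrightarrow B^+\to0,\qquad \nu(c)=\sum_{j<k}\mu_j\otimes c_j .$$
Let $m_i:R_i^+\otimes_{R_i}B\to B$ be multiplication. It sends the $i$-th component of $\nu(c)$ to $-\sum_{j<k}\Delta_{ij}c_j$. As $\Delta'$ is injective on $B^{k-1}$, the map $\nu$ is injective and its image meets $\bigoplus\ker m_i$ trivially.

By exactness, that image contains $\bigoplus\ker m_i$. So $\operatorname{Tor}_1^{R_i}(\mathbb C,B)=\ker m_i=0$, and $B$ is a free left $R_i$-module. Using $1-h_R^{-1}=\sum_i(1-h_{R_i}^{-1})$, the exact sequence gives
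$$h_B^{-1}=h_R^{-1}+(k-1)q^d. \tag{2}$$

Choose a graded complement $\tilde B$ to $I$ in $R$, and let $V_0$ have basis $\mu_1,\dots,\mu_{k-1}$. Multiplication $\bigoplus_r\tilde B\otimes(V_0\otimes\tilde B)^{\otimes r}\to R$ is onto, by induction on degree. By (2) it is bijective. As a complex, our dg algebra is therefore $\bigoplus_r\tilde B\otimes(V\otimes\tilde B)^{\otimes r}$, where $V$ is the contractible complex $s_i\mapsto\mu_i$. Its homology is $\tilde B$. ∎

## 3. Perturbing a sum of potentials

A *potential* in a finite set of variables $X$ is a linear combination of cyclic words. Write $\partial_x$ for the cyclic derivative, so that $\sum_x[x,\partial_xW]=0$. The *Ginzburg algebra* [Gi] is
$$\mathcal G(W)=\mathbb C\langle x,x^*,\theta\rangle,\qquad dx^*=\partial_xW,\qquad d\theta=\sum_x[x,x^*],$$
with $x,x^*,\theta$ in homological degrees $0,1,2$.

Give the variables positive integer degrees. Call $W\neq0$ *regular* if it is homogeneous, its words have length at least $3$, and $\mathcal G(W)$ is acyclic with embeddable $H_0$.

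Let $X=X_1\sqcup\dots\sqcup X_k$, and let $\deg_i$ denote the degree in the variables of colour $i$. Fix a countable subgroup $\Gamma\subset\mathbb R$, and let $\Lambda$ be the complex Novikov field with exponents in $\Gamma$. Fix positive reals $\lambda_1,\dots,\lambda_k$ that are $\mathbb Z$-linearly independent modulo $\Gamma$. For $a\in\Gamma$ and a word $w$, put
$$v(T^aw)=a+\sum_i\lambda_i\deg_iw .$$
Let $\mathcal F$ be the algebra of series $\sum c_{a,w}T^aw$ with finitely many terms below each valuation. By independence of the $\lambda_i$, the *initial form* of a series (its part of least valuation) is $T^a$ times a multihomogeneous polynomial. We complete potentials in the same way.

**Theorem 3.1.** *Let $k\ge2$, and let $W_i$ be a regular potential in $X_i$. Let $W$ be any completed potential with $v(W-\sum W_i)>\max_i v(W_i)$. Give $J=\mathcal F/\overline{(\partial_xW:x\in X)}$ the quotient valuation. Then:*

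*(a) $J\ne0$, and its centre is $\Lambda$.*

*(b) For $x\in X$, the operator $p\otimes q\mapsto xp\otimes q-p\otimes qx$ on $J\widehat\otimes_\Lambda J$ raises every valuation by exactly $v(x)$.*

**Proof.** For a set $S$ of colours, put $X_S=\bigcup_{i\in S}X_i$ and
$$\mu_S(W)=\sum_{x\in X_S}[x,\partial_xW].$$
A cyclic word *crosses* $S$ if it has letters both inside and outside $X_S$. Only crossing words contribute to $\mu_S$.

A substitution $x\mapsto x+(\text{higher valuation})$ is an isometric automorphism of $\mathcal F$ that preserves initial forms. By the chain rule it respects Jacobian ideals. We may therefore apply such substitutions to $W$, since the proof of (b) will use only the initial form of $x$.

*Step 1: normal form.* We maintain a partition of the colours into *blocks*, and a family $\mathcal S$ of subsets of blocks. The indicator functions of the blocks and of the members of $\mathcal S$ will form a basis of $\mathbb Z^k$.

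For $S\in\mathcal S$, let $T^{a_S}\Psi_S$ be the initial form of the part of $W$ crossing $S$. Let $\ell_S$ be its valuation, and put $\bar\mu_S=\mu_S(\Psi_S)$. Let $\ell$ be the largest of the numbers $v(W_i)$ and $\ell_S$. Besides the hypothesis on $W$, we maintain three conditions.

1. Every term crossing a block has valuation greater than $\ell$.
2. $\Psi_S$ involves only colours of the block containing $S$.
3. For each block $C$, the dg algebra $\mathcal G_C$ is acyclic, and $R_C=H_0(\mathcal G_C)$ is embeddable. Here $\mathcal G_C$ is the free product of the $\mathcal G(W_i)$, $i\in C$, with a free generator $s_S$ adjoined for each $S\in\mathcal S$ contained in $C$, where $ds_S=\bar\mu_S$.

Start with singleton blocks and $\mathcal S=\emptyset$. If no term crosses a block, stop. Otherwise let $T^a\Psi$ be the initial form of the sum of such terms. Its valuation is some $\ell'>\ell$. By multihomogeneity, all words of $\Psi$ involve the same blocks $C_1,\dots,C_r$, with $r\ge2$.

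Cut each cyclic word of $\Psi$ open at a place where the block changes, and sum over all such places. Call the result $\tilde P$. Write its image in $R_{C_1}*\cdots*R_{C_r}$ as $P=\sum_{i\ne j}P_{ij}$, according to the first and last block. The image of $\mu_{C_i}(\Psi)$ is then $\sum_j(P_{ij}-P_{ji})$, because cuts inside a block cancel.

*Case 1: $P\ne0$.* The element $P$ is invariant under cyclic rotation of tensor factors. A nonzero component and its rotations give a closed walk through all $r$ vertices, so the graph of the $P_{ij}$ is strongly connected. Merge $C_1,\dots,C_r$ into one block, and add $C_1,\dots,C_{r-1}$ to $\mathcal S$.

Conditions 1 and 2 hold with $\ell=\ell'$. Condition 3 follows from Theorem 2.1. Indeed, free products preserve quasi-isomorphisms by the Künneth formula. So does adjoining the new generators, as one sees by filtering by their number.

*Case 2: $P=0$.* Let $\tilde P^{(m)}$ be the part of $\tilde P$ coming from cyclic words with $m$ changes of block. Each $\tilde P^{(m)}$ maps to zero, and $\Psi=\sum_m\tilde P^{(m)}/m$ as a potential. Hence, as a potential,
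$$\Psi=\sum_i\sum_{x\in X_i}f_x\,\partial_xW_i+\sum_{S\in\mathcal S}g_S\,\bar\mu_S,$$
where each summand has the multidegree of $\Psi$.

At the start of a run of Case 2 steps, fix $\eta>0$ smaller than the gap above each valuation $\le\ell$ occurring in $W$. Apply, one at a time, the substitutions $x\mapsto x-T^af_x$ and the conjugations
$$x\mapsto(1+\gamma_S)\,x\,(1+\gamma_S)^{-1}\quad(x\in X_S),\qquad\gamma_S=-T^{a-a_S}g_S .$$

The first kind affects only terms containing $x$, and each replacement raises valuation by $\ell'-v(W_i)\ge\eta$. The second kind affects only terms crossing $S$, and $v(\gamma_S)=\ell'-\ell_S\ge\eta$. Their leading effects on $W$ are $-T^af_x\partial_xW_i$ and $-T^ag_S\bar\mu_S$. So in total $W$ changes by $-T^a\Psi$ plus terms of valuation at least $\ell'+\eta$. Conditions 1–3 persist, and the same $\eta$ serves for the next step.

Case 1 occurs at most $k-1$ times. In an infinite run of Case 2 steps, finitely many steps always raise $\ell'$ by $\eta$. Thus $\ell'\to\infty$ and the substitutions converge. In the end, therefore, conditions 1–3 hold and no term of $W$ crosses a block.

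*Step 2: flatness.* Let $\bar{\mathcal G}$ be the free product of the $\mathcal G_C$, with differential $\bar d$. It is acyclic. Its $H_0$ is the multigraded domain $\bar J=*_CR_C$, in which every $x\in X$ is nonzero. Write $\bar J=\mathbb C\langle X\rangle/\bar I$.

Since $\mu_C(W)=0$ for each block $C$, we have $\mu_{\{i\}}(W)=\sum_Sn_{iS}\,\mu_S(W)$ for some integers $n_{iS}$. Give the generators of $\bar{\mathcal G}$ the valuations
$$v(x^*)=v(W_i)-v(x)\ \ (x\in X_i),\qquad v(\theta_i)=v(W_i),\qquad v(s_S)=\ell_S-a_S .$$
On the completion of $\bar{\mathcal G}\otimes\Lambda$, define
$$dx^*=\partial_xW,\qquad ds_S=T^{-a_S}\mu_S(W),\qquad d\theta_i=\sum_{x\in X_i}[x,x^*]-\sum_Sn_{iS}T^{a_S}s_S .$$
Then $d^2=0$. The map $\bar d$ is homogeneous for $v$, and $d-\bar d$ raises valuation by at least some $\eta_0>0$. The closure of the degree-zero boundaries is the closed Jacobian ideal $\mathcal I$.

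Let $0\neq f=d\xi$ have homological degree zero. The components of $\xi$ of valuation below $\min(v(\xi)+\eta_0,v(f))$ are $\bar d$-cycles, hence $\bar d$-boundaries. Subtracting $d$ of their primitives from $\xi$ raises $v(\xi)$ to at least that minimum. After finitely many repetitions, $v(\xi)=v(f)$. So the initial form of $f$ lies in $T^a\bar I$ for some $a$. The same then holds for every nonzero $f\in\mathcal I$.

Choose a set $\mathcal B\ni1$ of words forming a basis of $\bar J$, and let $\mathcal F_{\mathcal B}$ be its closed $\Lambda$-span. By the preceding paragraph, $\mathcal F_{\mathcal B}\to J$ preserves valuations. It is also onto. Indeed, each generator $\partial_xW_i$ or $\bar\mu_S$ of $\bar I$ is congruent modulo $\mathcal I$ to a series of valuation higher by at least $\eta_0$, so successive reduction converges.

Thus $J\neq0$, and initial forms in $J$ and $J\widehat\otimes J$ are computed in $\bar J$ and $\bar J\otimes\bar J$. The operator in (b) is injective on $\bar J\otimes\bar J$: look at the highest degree in the left factor and use that $\bar J$ is a domain. This proves (b).

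*Step 3: the centre.* Suppose $J$ has a nonscalar central element. Subtract its coefficient at $1\in\mathcal B$ and take the initial form. This gives a nonzero multihomogeneous central $z\in\bar J$ with $\deg_jz>0$ for some $j$. Choose $i\ne j$.

The acyclic free dg algebra $\bar{\mathcal G}$ gives the standard free bimodule resolution
$$0\to\bigoplus_l\bar J\theta_l\bar J\to\bigoplus_x\bar Jx^*\bar J\oplus\bigoplus_S\bar Js_S\bar J\to\bigoplus_x\bar Jx\bar J\to\bar J\otimes\bar J\to\bar J\to0,$$
in which $\theta_i\mapsto\sum_{x\in X_i}[x,x^*]$. The chain map $m\mapsto zm-mz$ induces zero on $\bar J$, so it is null-homotopic. Evaluating the homotopy identity on $\theta_i$ and taking the $\theta_i$-component gives
$$z\otimes1-1\otimes z=\sum_n(x_np_n\otimes q_n-p_n\otimes q_nx_n),\qquad x_n\in X_i .$$
Keep only the terms whose right factor has $\deg_j=0$. This removes $1\otimes z$ and preserves the form of the sum. Applying $p\otimes q\mapsto qp$ now gives $z=0$, a contradiction. ∎

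## 4. The potential of a Lagrangian

Let $L$ be a closed connected oriented Lagrangian in a closed symplectic 6-manifold. It is spin, and its Maslov indices are even. Put $H=H^*(L;\mathbb C)$, and let $\Lambda_0$ be the Novikov ring. We use the filtered $A_\infty$ algebra of [FOOO], in the cyclic model constructed in [Fu2].

**(F1)** [Fu2, Theorem 1.1 and Corollary 12.1]. *There is a curved $A_\infty$ structure $\mathfrak m_n=\sum_\beta T^{\omega(\beta)}\mathfrak m_{n,\beta}$ on $H\otimes\Lambda_0$, with exponents in a discrete submonoid of $[0,\infty)$. The map $\mathfrak m_{n,\beta}$ has degree $2-n-\operatorname{Maslov}(\beta)$. The energy-zero part is a minimal model of the de Rham algebra. The class $\mathbf 1\in H^0$ is a strict unit, and the structure is cyclic for the Poincaré pairing.*

**(F2)** [FOOO, Theorem F and §5.3]; see also [Cho]. *A Hamiltonian isotopy induces a homotopy equivalence of Floer $A_\infty$ bimodules over the Novikov field, with bounded energy loss. No bounding cochain is required. The bimodule of $(L,L)$ is the diagonal bimodule, and that of a disjoint pair is zero.*

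So if $L$ is displaceable, then $T^\kappa\operatorname{id}$ is null-homotopic over $\Lambda_0$ on the diagonal bimodule, for some $\kappa\geq0$. This property is invariant under filtered homotopy equivalence of algebras, so it does not depend on the model. Explicitly, $T^\kappa\operatorname{id}$ is the coboundary of a family
$$\mathfrak h:H^{\otimes p}\otimes H\otimes H^{\otimes q}\to H\otimes\Lambda_0\qquad(p,q\ge0).$$

We may take $\mathfrak h$ *normalized*, meaning that it vanishes when one of the $p+q$ outer inputs is $\mathbf 1$. Indeed, at energy zero the quotient of the cochain complex by the normalized subcomplex has the usual contraction. The rest of the differential is divisible by a positive power of $T$, so the perturbation lemma contracts the quotient over $\Lambda_0$.

Let $\Gamma$ be generated by the exponents in $\mathfrak m$ and, in the displaceable case, by $\kappa$ and the exponents in $\mathfrak h$.

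Choose a basis $e_a$ of $H^1$, with dual basis $e^a$ of $H^2$, and take noncommuting variables $y_a$. For a word $w=y_{a_1}\cdots y_{a_n}$, write $e_w=(e_{a_1},\dots,e_{a_n})$. By parity,
$$\sum_ww\,\mathfrak m(e_w)=Z\,\mathbf 1+\sum_ar_a\,e^a\qquad\text{with } Z,r_a\in\Lambda_0\langle\langle y\rangle\rangle. \tag{3}$$
Cyclic symmetry carries no signs on inputs of degree one. Hence $r_a=\partial_{y_a}W$, where
$$W=\sum_{w,a}\frac{\langle\mathfrak m(e_w),e_a\rangle}{\operatorname{length}(w)+1}\;w\,y_a .$$

Let $W^0$ be the energy-zero part of $W$, and let $I^0$ be its closed Jacobian ideal. By Chen's theorem [Ch], $\mathbb C\langle\langle y\rangle\rangle/I^0$ is the completion $\Pi$ of $\mathbb C[\pi_1L]$ at its augmentation ideal.

**Lemma 4.1.** *Let $L$ be as in Theorem A. There are formal coordinates $X=X_1\sqcup\dots\sqcup X_k$ on $\mathbb C\langle\langle y\rangle\rangle$, with positive integer degrees, in which*
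$$W^0=W_1+\dots+W_k+(\text{terms of degree}>2N).$$
*Here $N$ is an integer, and each $W_i$ is a regular potential in $X_i$ of degree $2N$.*

**Proof.** Consider first case 1 of the theorem. Ideals in complete algebras are understood to be closed.

*Coordinates.* Write $\pi_1M_i=K_i\rtimes\langle\tau_i\rangle$ with $H_1(K_i;\mathbb C)$ finite-dimensional. Let $\alpha$ index the Jordan blocks of eigenvalue $1$ of the $\tau_i$ on these spaces. Denote the colour of a block by $i(\alpha)$ and its size by $m_\alpha$. There are $b_1(M_i)-1\ge1$ blocks of colour $i$.

Let $\mathfrak n\subset\Pi$ be generated by all $g-1$ with $g\in\bigcup K_i$. The rule $g\mapsto g-1$ defines $\tau_i$-equivariant maps $H_1(K_i;\mathbb C)\to\mathfrak n/\mathfrak n^2$. They factor through the generalized $1$-eigenspaces, because conjugation on $\Pi$ is pro-unipotent. Put $t_i=\log\tau_i$, and let $h_\alpha\in\mathfrak n$ lift the image of a generator of block $\alpha$. Then
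$$\Pi/\mathfrak n^2\cong\mathbb C\langle\langle t,h\rangle\rangle/\big((h)^2+(\rho_\alpha)\big),\qquad\rho_\alpha=\operatorname{ad}_{t_{i(\alpha)}}^{m_\alpha}h_\alpha .$$
Indeed, the relations hold on the left, which gives a map from right to left. Its inverse sends $\tau_i$ to $e^{t_i}$, and sends $g\in K_i$ to $1$ plus the projection of its class to the generalized $1$-eigenspace. The group $\pi_1Q$ maps trivially to $\Pi$, because $b_1(Q)=0$.

These relations have no linear terms. So lifts of $t_i,h_\alpha$ are formal coordinates on $\mathbb C\langle\langle y\rangle\rangle$, and in these coordinates
$$I^0+(h)^2=(\rho_\alpha)+(h)^2. \tag{4}$$
Let $X_i$ consist of $t_i$ and the $h_\alpha$ of colour $i$.

*The lowest terms.* Since $I^0\subset(h)$, every term of $W^0$ contains at least two letters $h$. Let $W^{(2)}$ be the part with exactly two. By (4), the elements $\partial_{h_\alpha}W^{(2)}$ generate the same closed $\mathbb C\langle\langle t\rangle\rangle$-bimodule as the $\rho_\alpha$, which are minimal generators. Hence
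$$\partial_{h_\alpha}W^{(2)}=\sum_\beta\big(c_{\alpha\beta}\,\rho_\beta+\text{terms in }h_\beta\text{ with more than }m_\beta\text{ letters }t\big)$$
for an invertible complex matrix $c$.

The part of $W^{(2)}$ containing $h_\alpha$ and $h_\beta$ can be recovered from either derivative. So each of its terms has at least $\max(m_\alpha,m_\beta)$ letters $t$, and $c_{\alpha\beta}=0$ if $m_\alpha>m_\beta$. If $m_\alpha=m_\beta=m$, the same comparison shows that $c_{\alpha\beta}=0$ unless the colours agree, and that $c_{\beta\alpha}=(-1)^mc_{\alpha\beta}$. Thus $c$ is block triangular, and its diagonal block for each colour and each size is invertible.

Take $N>3\max m_\alpha$, and set $\deg t_i=2$ and $\deg h_\alpha=N-m_\alpha$. Terms with at least three letters $h$ then have degree greater than $2N$. The remaining terms have degree at least $2N$. The part of degree $2N$ is $\sum_iW_i$, where
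$$W_i=\tfrac12\sum c_{\alpha\beta}\,h_\alpha\operatorname{ad}_{t_i}^{m_\beta}h_\beta ,$$
summed over $\alpha,\beta$ of colour $i$ with $m_\alpha=m_\beta$.

In case 2, the cubic part of $W^0$ is given by the cup product. In suitable linear coordinates it is $\sum_it_i\sum_j[a_{ij},b_{ij}]$. This has the form above with all $m_\alpha=1$. We take $N=3$, so that every variable has degree $2$.

*Regularity.* Fix $i$, and put $t=t_i$ and $R=H_0(\mathcal G(W_i))$. Let $V$ have basis $h_{\alpha,j}=\operatorname{ad}_t^jh_\alpha$, for $\alpha$ of colour $i$ and $0\le j<m_\alpha$. The relations of $R$ are the $\rho_\alpha$ and
$$\varpi=\partial_tW_i=\sum_{m_\alpha=m_\beta}\ \sum_{j+l=m_\alpha-1}(-1)^jc_{\alpha\beta}\,h_{\beta,l}\,h_{\alpha,j}.$$
This is a nondegenerate skew tensor, so $\varpi=\sum[a_j,b_j]$ in some homogeneous basis of $V$. All the relations are Lie elements. Hence $R$ is a universal enveloping algebra, and it is embeddable by [Co1].

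The quotient by the $\rho_\alpha$ alone is the Ore extension of the tensor algebra $\mathrm T(V)$ by $t$. There $[t,\varpi]=0$, because $\sum_x[x,\partial_xW_i]=0$. So $R\cong(\mathrm T(V)/(\varpi))\otimes\mathbb C[t]$ as a graded space. The leading word $a_1b_1$ of $\varpi$ has no self-overlap, and therefore
$$h_R^{-1}=(1-q^2)(1-h_V+q^{2N-2})=1-\sum_{x\in X_i}q^{\deg x}+\sum_{x\in X_i}q^{2N-\deg x}-q^{2N}. \tag{5}$$

The complex $\mathbb C\otimes^{\mathbf L}_{\mathcal G(W_i)}R$ is
$$\theta R\to\bigoplus_x x^*R\to\bigoplus_x xR\to R .$$
It has $H_0=\mathbb C$ and $H_1=0$ by the presentation of $R$. It has $H_3=0$ because $R$ is a domain. Then (5) forces $H_2=0$. If $H_n(\mathcal G(W_i))$ were the first nonzero homology with $n>0$, this complex would have homology $\mathbb C\otimes_RH_n(\mathcal G(W_i))\ne0$ in degree $n+1$. So $\mathcal G(W_i)$ is acyclic. ∎

## 5. Proof of Theorem A

Suppose $L$ is displaceable, and use the coordinates of Lemma 4.1. Choose the $\lambda_i$, independent modulo $\Gamma$, small and close to one another. We require $2N\max\lambda_i$ to be less than $(2N+1)\min\lambda_i$, and less than every positive exponent in $\mathfrak m$. Then $\Lambda_0\langle\langle X\rangle\rangle\subset\mathcal F$, and $W$ satisfies the hypothesis of Theorem 3.1. Let $J$ be its Jacobi algebra. By the chain rule, the $r_a$ also generate the closed ideal defining $J$.

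**The Floer complex.** Sum the $A_\infty$ relations for the inputs $e_w$, with coefficients $w\in J$. By (3) and unitality, the result is $\sum_a[Z,y_a]e_a=0$. So $Z$ is central in $J$, and $Z\in\Lambda$ by Theorem 3.1(a).

Put $\mathcal C^j=J\widehat\otimes H^j\widehat\otimes J$. On $\mathcal C=\bigoplus\mathcal C^j$ define the odd operator
$$d(p\otimes\xi\otimes q)=\sum_{w,w'}wp\otimes\mathfrak m(e_w,\xi,e_{w'})\otimes qw' .$$
Define $\mathsf h$ by the same formula with $\mathfrak h$ in place of $\mathfrak m$. Both sums converge and give continuous operators, because $v(y_a)>0$.

The $A_\infty$ relations give
$$d^2(p\otimes\xi\otimes q)=p\otimes\xi\otimes qZ-Zp\otimes\xi\otimes q=0 .$$
In the homotopy relation, the terms with (3) inserted in an outer input vanish, since $r_a=0$ in $J$ and $\mathfrak h$ is normalized. Hence
$$d\mathsf h+\mathsf hd=T^\kappa . \tag{6}$$

Let $d_1$ be the part of $d$ that raises degree by one, and let $\mathrm{vol}$ generate $H^3$. We need three facts.

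**(i)** *If $\zeta_n\in\mathcal C^0$ and $d\zeta_n\to0$, then $\zeta_n\to0$.*

Write $\Theta_f(p\otimes q)=fp\otimes q-p\otimes qf$. By unitality, $d\zeta=-\sum_a(\Theta_{y_a}\zeta)e_a$ for $\zeta\in\mathcal C^0$. Any $x\in X$ is a complex power series in the $y_a$, so the Leibniz rule gives $v(\Theta_x\zeta)\ge v(d\zeta)$. Now apply Theorem 3.1(b).

**(ii)** *Define $\varepsilon:\mathcal C\to J$ by $p\otimes\mathrm{vol}\otimes q\mapsto qp$ on $\mathcal C^3$, and by zero in other degrees. Then $\varepsilon d=0$.*

By cyclicity and unitality, only the cup product has an output that pairs nontrivially with $\mathbf 1$. So, up to an overall sign, the only component of $d$ landing in $\mathcal C^3$ is
$$p\otimes e^a\otimes q\ \mapsto\ p\otimes\mathrm{vol}\otimes qy_a-y_ap\otimes\mathrm{vol}\otimes q, \tag{7}$$
and $\varepsilon$ kills it.

**(iii)** *The kernel of $d_1$ on $\mathcal C^2$ lies in the closure of $d_1\mathcal C^1$.*

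Let $\Omega$ be the completed free $J$-bimodule on symbols $\mathsf Dx$, $x\in X$, and let $\mathsf D:\mathcal F\to\Omega$ be the continuous $\Lambda$-linear derivation. The $\mathsf Dy_a$ form another basis of $\Omega$. Identify $\mathcal C^2$ with $\Omega$ by $p\otimes e^a\otimes q\mapsto q\,(\mathsf Dy_a)\,p$. Identify $\mathcal C^3$ with $J\widehat\otimes J$ by $p\otimes\mathrm{vol}\otimes q\mapsto q\otimes p$.

Then (7) becomes the bimodule map $\mathsf Df\mapsto f\otimes1-1\otimes f$. By cyclicity, $d_1(p\otimes e_a\otimes q)=q\,(\mathsf Dr_a)\,p$. So $\mathsf D$ descends to a derivation $J\to\bar\Omega$, where $\bar\Omega=\Omega/\overline{d_1\mathcal C^1}$. Following (7) by $q\otimes p\mapsto-q\,\mathsf Dp$ gives the quotient map $\Omega\to\bar\Omega$. This proves (iii).

**The contradiction.** Let $o=1\otimes\mathrm{vol}\otimes1$, so that $do\in\mathcal C^2\oplus\mathcal C^0$. The $\mathcal C^3$-component of $d^2o=0$ shows that $d_1$ kills the $\mathcal C^2$-component of $do$. By (iii) there are $b_n\in\mathcal C^1$ with
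$$d(o-b_n)=\eta_n+\zeta_n,\qquad\eta_n\in\mathcal C^2,\quad\zeta_n\in\mathcal C^0,\quad\eta_n\to0 .$$
Since $d^2=0$, we have $d\zeta_n=-d\eta_n\to0$. So $\zeta_n\to0$ by (i). Now apply (6) to $o-b_n$, and then apply $\varepsilon$. By (ii),
$$T^\kappa=\varepsilon\,\mathsf h(\eta_n+\zeta_n)\longrightarrow0\quad\text{in }J .$$
Thus $J=0$, contradicting Theorem 3.1(a). ∎

## References

[Ad] S. I. Adian, *Defining relations and algorithmic problems for groups and semigroups*, Proc. Steklov Inst. Math. 85 (1966).

[An] D. Anick, *Non-commutative graded algebras and their Hilbert series*, J. Algebra 78 (1982); *Inert sets and the Lie algebra associated to a group*, J. Algebra 111 (1987).

[Ch] K.-T. Chen, *Iterated path integrals*, Bull. Amer. Math. Soc. 83 (1977).

[Cho] C.-H. Cho, *On the obstructed Lagrangian Floer theory*, arXiv:0909.1251.

[CHL] C.-H. Cho, H. Hong, S.-C. Lau, *Noncommutative homological mirror functor*, Mem. Amer. Math. Soc. 271 (2021).

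[Co1] P. M. Cohn, *On the embedding of rings in skew fields*, Proc. London Math. Soc. 11 (1961).

[Co2] P. M. Cohn, *Skew Fields: Theory of General Division Rings*, Cambridge Univ. Press, 1995.

[Da] M. Damian, *On the topology of monotone Lagrangian submanifolds*, Ann. Sci. Éc. Norm. Supér. 48 (2015).

[EEMS] T. Ekholm, Y. Eliashberg, E. Murphy, I. Smith, *Constructing exact Lagrangian immersions with few double points*, Geom. Funct. Anal. 23 (2013).

[EK] J. D. Evans, J. Kędra, *Remarks on monotone Lagrangians in $\mathbb C^n$*, Math. Res. Lett. 21 (2014).

[Fu1] K. Fukaya, *Application of Floer homology of Lagrangian submanifolds to symplectic topology*, in Morse Theoretic Methods in Nonlinear Analysis and in Symplectic Topology, Springer, 2006.

[Fu2] K. Fukaya, *Cyclic symmetry and adic convergence in Lagrangian Floer theory*, Kyoto J. Math. 50 (2010).

[FOOO] K. Fukaya, Y.-G. Oh, H. Ohta, K. Ono, *Lagrangian Intersection Floer Theory: Anomaly and Obstruction*, AMS/IP, 2009.

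[Gi] V. Ginzburg, *Calabi–Yau algebras*, arXiv:math/0612139.

[Gr] M. Gromov, *Pseudo holomorphic curves in symplectic manifolds*, Invent. Math. 82 (1985).

[Ir] K. Irie, *Chain level loop bracket and pseudo-holomorphic disks*, J. Topol. 13 (2020).

[LL] J. Lewin, T. Lewin, *An embedding of the group algebra of a torsion-free one-relator group in a field*, J. Algebra 52 (1978).

[Li] S. Li, *Floer theory on based loops and fundamental groups of Lagrangians in $\mathbb C^n$*, arXiv:2611.06574.

[OS] V. Oganesyan, Y. Sun, *Products and connected sums of spheres as monotone Lagrangian submanifolds*, arXiv:1905.08891.

[Sm] I. Smith, *A symplectic prolegomenon*, Bull. Amer. Math. Soc. 52 (2015).
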